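\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
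\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title{Exceptional Higgs bundles and the cohomology of Fomin--Kirillov algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each distinguished nilpotent orbit of a simple group $G$ gives components of the $\CC^*$-fixed locus in moduli spaces of $G$-Higgs bundles. Their local point counts are $p$-adic integrals of Igusa type. We prove that the homology underlying these integrals is a Noetherian ring, whose dimension is the rank of $G$, and we compute it in terms of Hessenberg varieties. For one orbit in each of $G_2$, $F_4$ and $E_8$, this ring is, up to a twist, the cohomology ring of the Fomin--Kirillov algebra $\Ee_3$, $\Ee_4$ or $\Ee_5$. We deduce the finite generation conjecture of Etingof and Ostrik for the Hopf algebras attached to $\Ee_4$ and $\Ee_5$. The same geometry shows, without a computer, that the Nichols algebra of transpositions in $S_5$ is finite-dimensional, with top degree $40$.
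\end{abstract}

\maketitle

\section{Introduction}

\subsection{Higgs bundles and Fomin--Kirillov algebras}

The non-archimedean approach to the Hausel--Thaddeus conjectures \cite{HT, GWZ, Man} has two steps. One compares $p$-adic integrals, and one identifies the cohomology which they compute. For $\GL_n$ the Betti numbers of the smooth moduli spaces are given by the formula of Schiffmann and Mellit \cite{Sch, Mel}, whose building blocks are symmetric powers of the curve. This article is about the building blocks which appear for other groups, and about the second step for them.

Let $G$ be a simple adjoint group over $\CC$ and let $e \in \fg$ be a distinguished nilpotent element. It defines a grading $\fg = \bigoplus \fg_i$ with $e \in \fg_1$. The Levi subgroup $L$ with Lie algebra $\fg_0$ acts on $V = \fg_1$ with an open orbit $\{f \neq 0\}$ and finite generic stabiliser $\Gamma$. For a curve $C$, let $\Qq_d(C)$ be the stack of $L$-bundles $E$ with a section $\phi$ of $V_E$ such that $f(\phi)$ has $d$ zeros. It comes with a map
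$$ \pi \colon \Qq_d(C) \longrightarrow \Sym^d C.$$
For a divisor $D$ of large degree, $\Qq_d(C)$ is a union of components of the $\CC^*$-fixed locus of the moduli of stable $D$-twisted $G$-Higgs bundles (Proposition \ref{higgs}). Over a finite field, the point counts of the fibres of $\pi$ over divisors $d \cdot z$ are, up to normalisation, the coefficients of the Igusa integral $\int_{V(\Oo_F)} |f|^s$.

Three orbits stand out. They have $\Gamma = S_n$, and $V$ is the space which parametrises rings of rank $n$ in the work of Delone--Faddeev, Wright--Yukie and Bhargava. We write $N = \dim V$.
\begin{equation}\label{table}
\begin{array}{c|c|c|c|c|c}
n & \text{orbit} & V & N & \operatorname{rank} G & \dim \Ee_n \\ \hline
3 & G_2(a_1) & \Sym^3 \CC^2 & 4 & 2 & 12\\
4 & F_4(a_3) & \CC^2 \otimes \Sym^2 \CC^3 & 12 & 4 & 576\\
5 & E_8(a_7) & \CC^4 \otimes \Lambda^2 \CC^5 & 40 & 8 & 8294400
\end{array}
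\end{equation}
The last column refers to the quadratic algebras $\Ee_n$ of Fomin and Kirillov \cite{FK}. For $n \leq 5$ they are cocycle twists of the Nichols algebras $\BB_n$ of transpositions, see Section \ref{nichols}.

Ellenberg, Tran and Westerland \cite{ETW} related quantum shuffle algebras to Hurwitz spaces and pointed out the parallel with rings of small rank. Kapranov and Schechtman \cite{KaS} identified the cohomology of a Nichols algebra with the stalks of an intersection complex on $\Sym^d \CC$. Chang \cite{Cha} then used the representations in (\ref{table}) to construct small resolutions of Hurwitz spaces, and related the invariant part of the cohomology of $\BB_n$ to Igusa integrals. This concerns the additive structure. We study the ring structure.

\subsection{Finite generation}

Etingof and Ostrik \cite{EO} conjectured that the cohomology ring of a finite-dimensional Hopf algebra is finitely generated, and that the cohomology of a finite-dimensional module is finitely generated over it. For pointed Hopf algebras with abelian group of group-like elements, see \cite{AAPW}. The algebras $\Ee_n \# \CC S_n$ are the basic examples with non-abelian group. \c{S}tefan and Vay \cite{SV} settled the case $n=3$ by computing the ring. As far as we know, the cases $n = 4$ and $n=5$ were open.

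\begin{theorem}[Finite generation, Theorem \ref{mainthm}]\label{thm1}
Let $n \in \{3,4,5\}$ and let $A$ be $\BB_n$ or $\Ee_n$. Then $\Ext^*_A(\CC,\CC)$ is a finite module over a finitely generated central subalgebra, of Krull dimension $2$, $4$ and $8$ respectively. The conjecture of Etingof and Ostrik holds for $A \# \CC S_n$.
\end{theorem}

The Krull dimensions are the ranks of $G_2$, $F_4$ and $E_8$. Theorem \ref{thm1} is deduced from a statement about all distinguished orbits. In Section \ref{framing} we define a framed version $Q_d$ of $\Qq_d$ over the affine line. Its homology is that of the fibre of $\pi$ over $d \cdot 0$. Gluing makes $\Rr = \bigoplus_d H_*(Q_d)$ a ring.

\begin{theorem}[Theorem \ref{fg}, Proposition \ref{paving}]\label{thm2}
For every distinguished nilpotent orbit of $G$, the ring $\Rr$ is a finite module over a finitely generated central subalgebra of Krull dimension $\operatorname{rank} G$. Moreover
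$$ H_i(Q_d) \simeq \bigoplus_{g \in \Gamma} \ \bigoplus_{\lambda} H^{2\delta(\lambda) - i}(H_\lambda^g),$$
where $\lambda$ runs over an explicit finite set of cocharacters of $L$ depending on $d$, the $H_\lambda^g$ are smooth projective Hessenberg varieties, and $\delta(\lambda)$ is given by (\ref{delta}).
\end{theorem}

\subsection{Finite dimension}

The finite-dimensionality of $\BB_5$ is known from Gr\"obner basis computations, see \cite{FK, GG}. We obtain a proof which also explains the top degree.

\begin{proposition}[Proposition \ref{top}]
For $n \in \{3,4,5\}$, the algebra $\BB_n$ is non-zero in degree $N = \dim V$ and vanishes in higher degrees.
\end{proposition}

The same argument gives an analogue of the Riemann--Roch theorem for the fixed components: $\Qq_d(C) \to \Pic^d(C)$ is smooth when $d > N(2g_C-2)$, where $g_C$ is the genus of $C$.

Our results concern individual fixed components. They do not give a closed formula for the Betti numbers of the whole moduli space of $G$-Higgs bundles, nor a new case of mirror symmetry. They say nothing about $\Ee_n$ for $n \geq 6$.

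\subsection{About the proof}

The fibre of $\pi$ over $d \cdot 0$ lies in an affine Grassmannian, and the Cartan decomposition cuts it into affine bundles over Hessenberg varieties. This is the method of De Concini--Lusztig--Procesi \cite{DLP} and Goresky--Kottwitz--MacPherson \cite{GKM}. The main step is Lemma \ref{leading}, which computes the leading term of a product in $\Rr$. Finite generation then follows from Gordan's lemma. This step is modelled on the proof by Braverman, Finkelberg and Nakajima that Coulomb branches are of finite type \cite[\S 6]{BFN}.

The graded pieces of $\BB_n$ are spaces of vanishing cycles \cite{KaS}. On $Q_d$ they become the vanishing cycles of a function on a smooth space. Sato's identity for the gradient of $\log f$ shows that this function has no critical point when $d>N$.

For the representations (\ref{table}), Propositions \ref{smooth} and \ref{small} and the additive part of Proposition \ref{bar} are essentially contained in \cite{Cha, KaS}. We give proofs because we need framings and products.

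\subsection{Organisation of the article}

Section \ref{prelim} introduces the representations, the moduli spaces and the ring $\Rr$. Section \ref{central} describes the central fibre. Finite generation of $\Rr$ is proven in Section \ref{sectionfg}. In Section \ref{interpretation} we interpret these results in terms of Nichols algebras and of Higgs bundles.

\section{Preliminaries}\label{prelim}

We work over $\CC$, and homology and cohomology have complex coefficients.

\subsection{\'Etale representations}

Let $L$ be a connected reductive group with Lie algebra $\fl$. A representation $V$ is \emph{\'etale} if $\dim V = \dim L =: N$ and some $v \in V$ has finite stabiliser $\Gamma$. We fix such $V$ and $v$. We assume that a central cocharacter of $L$ acts on $V$ with weight one. The pairs $(L, \fg_1)$ of the introduction are examples. We denote by $m$ the exponent of $\Gamma$ and put $\zeta = e^{2\pi i/m}$.

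The determinant $f(x)$ of the map $\fl \to V$, $\xi \mapsto \xi x$, is homogeneous of degree $N$. It satisfies $f(kx) = \chi(k) f(x)$ with $\chi = \det_V$. The set $V^\circ = \{f \neq 0\}$ is the orbit of $v$, and $k \mapsto k^{-1}v$ is a $\Gamma$-torsor $L \to V^\circ$. The next lemma goes back to Sato \cite{SK}.

\begin{lemma}\label{sato}
The dual representation $V^*$ is \'etale. Let $f^*$ be its determinant. The map $\dlog f$ is a finite morphism from $V^\circ$ to $\{f^* \neq 0\}$, and $f^*(\dlog f(x)) \cdot f(x)$ is a non-zero constant.
\end{lemma}

\begin{proof}
Choose a Hermitian form on $V$ invariant under a maximal compact subgroup, and let $x_0$ maximise $|f|$ on the unit sphere. Then $\dlog f(x_0) = N \langle -, x_0 \rangle$. An element $\xi \in \fl$ kills this covector only if its adjoint $\xi^* \in \fl$ kills $x_0$, that is only if $\xi = 0$. So $\dlog f$ is an equivariant map between open orbits with finite stabilisers, hence finite. The product in the statement is $L$-invariant and non-zero at $x_0$.
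\end{proof}

\begin{notation}
Fix a maximal torus $T \subset L$ and a set of positive roots. We use $\alpha$ for roots of $L$ and $w$ for weights of $V$, counted with multiplicity. Their kernels cut $X_*(T)_\RR$ into finitely many relatively open cones, called \emph{faces}. For $\lambda \in X_*(T)_\RR$, let $P_\lambda$ be the parabolic subgroup with roots $\langle \alpha, \lambda \rangle \leq 0$, and let $V_\lambda$ be the sum of the weight spaces with $\langle w, \lambda \rangle \leq 0$. We put
$$ H_\lambda = \{ kP_\lambda \in L/P_\lambda \mid k^{-1} v \in V_\lambda \}, \qquad d(\lambda) = - \langle \chi, \lambda \rangle. $$
The Hessenberg variety $H_\lambda$ depends only on the face of $\lambda$. It is projective, and it is smooth since $k \mapsto k^{-1}v$ is \'etale. We call $\lambda$ and its face \emph{effective} if $H_\lambda \neq \emptyset$.
\end{notation}

\begin{lemma}\label{positive}
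Let $F$ be an effective face. Every $\mu \in \overline{F}$ is effective, and $d(\mu) > 0$ unless $\mu = 0$. In particular, the effective $\lambda$ with $d(\lambda)$ bounded form a bounded set.
\end{lemma}

\begin{proof}
For $\lambda \in F$ we have $V_\lambda \subset V_\mu$, so $V_\mu$ contains some $x \in V^\circ$. As $\overline F$ is a rational polyhedral cone, we may assume that $\mu$ is integral. Then $\mu(s)^{-1} x$ has a limit $x_0$ when $s \to 0$, and $f(\mu(s)^{-1}x) = s^{d(\mu)} f(x)$. Hence $d(\mu) \geq 0$. In case of equality $x_0$ lies in $V^\circ$ and is fixed by $\mu$, so $\mu = 0$.
\end{proof}

\subsection{The three exceptional representations}\label{three}

In the cases (\ref{table}), $L$ is the image in $\GL(V)$ of $\GL_2$, $\GL_2 \times \GL_3$ or $\GL_4 \times \GL_5$. We use three known facts.
\begin{itemize}
\item[(E1)] $\Gamma = S_n$ and $f$ is irreducible \cite{SK, WY}.
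\item[(E2)] There is an $L$-stable open set $V' \supset V^\circ$ such that $[V'/L]$ is the stack of finite flat Gorenstein covers of degree $n$, and $f = 0$ is their discriminant. This is the theorem of Casnati and Ekedahl \cite{CE, Cas}, in the form given in \cite{LVW}.
\item[(E3)] The log canonical threshold satisfies $\lct(f) \geq 7/10$. Indeed, the largest root of the $b$-function of $f$ is $-5/6$, $-3/4$ and $-7/10$ respectively \cite{Kim, Uka}, and one applies \cite[Theorem 10.6]{Kol}.
\end{itemize}

\subsection{Nichols algebras}\label{nichols}

Let $U_n$ have a basis $x_\tau$ indexed by the transpositions of $S_n$, with braiding
$$x_\sigma \otimes x_\tau \longmapsto - x_{\sigma \tau \sigma} \otimes x_\sigma.$$
The quantum shuffle algebra is $\bigoplus_d U_n^{\otimes d}$, where the product is the sum over all shuffles, each acting through its positive lift to the braid group. The \emph{Nichols algebra} $\BB_n$ is its subalgebra generated by $U_n$ \cite{Ros}. It is graded by $\mathbb{N} \times S_n$.

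The \emph{Fomin--Kirillov algebra} $\Ee_n$ has generators $x_{ij} = -x_{ji}$ and relations
$$x_{ij}^2 = 0, \qquad x_{ij}x_{kl} = x_{kl}x_{ij}, \qquad x_{ij}x_{jk} + x_{jk}x_{ki} + x_{ki}x_{ij} = 0$$
for distinct indices. For $n \leq 5$ it is a Nichols algebra \cite{MS, GG}, and it is obtained from $\BB_n$ by twisting the product by a $2$-cocycle of $S_n$ \cite{Ven}. We use this only to pass from $\BB_n$ to $\Ee_n$. For $n=5$ the first assertion rests on a computer calculation.

We write $\Ext^{k,d}$ for the part of cohomological degree $k$ and internal degree $d$.

\subsection{Moduli stacks}

Let $C$ be a smooth projective curve, or the root stack $\mathbf{P}$ of order $m$ of $\PP^1$ at $\infty$. Let $\Qq_d(C)$ be the stack of pairs $(E,\phi)$, where $E$ is an $L$-torsor on $C$ and $\phi \in H^0(C, V_E)$, such that $f(\phi)$ vanishes on a divisor of degree $d$. This is a stack of quasimaps in the sense of \cite{CKM}. For $C = \mathbf{P}$ we require that the divisor avoids $\infty$, so that $\pi$ takes values in $\Sym^d \CC$. Away from the divisor, $(E,\phi)$ is the same as a $\Gamma$-torsor.

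\begin{proposition}\label{smooth}
The stack $\Qq_d(C)$ is smooth and Deligne--Mumford of pure dimension $d$, and $\pi$ is proper.
\end{proposition}

\begin{proof}
Deformations are governed by the complex $\fl_E \to V_E$, $\xi \mapsto \xi\phi$. This map is injective, and its cokernel is a torsion sheaf of length $d$. So there are no infinitesimal automorphisms and no obstructions, and the tangent space is the space of sections of the cokernel.

Suppose that $C$ is a curve and that $E$ has Harder--Narasimhan type $-\lambda$. The section $\phi$ lies in the step of the Harder--Narasimhan filtration of $V_E$ with non-negative slopes, which is modelled on $V_\lambda$. Hence $\lambda$ is effective, and $d(\lambda) = \deg V_E = d$. By Lemma \ref{positive} only finitely many types occur, so the stack is of finite type. For $\mathbf{P}$ we apply this after pulling back to a finite cover by $\PP^1$.

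It remains to check the valuative criterion. Let $R$ be a discrete valuation ring, with a relative divisor $\Delta \subset C_R$ and a pair on the generic fibre with that divisor. After a ramified extension of $R$, the $\Gamma$-torsor extends to $C_R \setminus \Delta$, by Abhyankar's lemma and purity. The pair is then defined outside finitely many closed points of a regular surface. Torsors under reductive groups extend uniquely across such points \cite[Th\'eor\`eme 6.13]{CTS}, and so do sections. Isomorphisms extend for the same reasons.
\end{proof}

\subsection{Framings and the ring $\Rr$}\label{framing}

Let $t$ be the coordinate on $\CC \subset \mathbf{P}$. Let $Q_d \to \Qq_d(\mathbf{P})$ be the $\Gamma$-cover given by the choice of a point of the $\Gamma$-torsor above $\infty$. It is a smooth algebraic space, proper over $\Sym^d \CC$, and we regard it as a complex manifold.

A $\Gamma$-torsor on a punctured neighbourhood of $\infty$ extends uniquely to $\mathbf P$. So by GAGA, $Q_d$ parametrises holomorphic pairs $(E,\phi)$ on $\CC$ with a \emph{framing}, meaning a trivialisation of the $\Gamma$-torsor on $\{\operatorname{Im} t \ll 0\}$. The group $\Gamma$ acts by changing the framing, and $\CC$ acts by translations. For $U \subset \CC$ we write $Q_d(U) = \pi^{-1}(\Sym^d U)$, and we put $X^d = Q_d(\{0\})$.

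Let $U$ lie to the left and $U'$ to the right of a vertical line. Framings trivialise the $\Gamma$-torsors along this line. We can therefore glue, and we obtain an embedding
\begin{equation}\label{glue}
Q_a(U) \times Q_b(U') \hookrightarrow Q_{a+b}.
\end{equation}
Cutting along the line shows that its image is $\pi^{-1}(\Sym^a U \times \Sym^b U')$.

The same construction works for disjoint discs, once they are joined to the region of the framing by disjoint paths. Together with translations, it shows that $\pi$ is locally trivial over the stratum of divisors $\sum d_j z_j$ with given multiplicities, with fibre $\prod X^{d_j}$. Thus
$$K_d = R\pi_* \CC_{Q_d}[d]$$
is a self-dual complex, constructible for the stratification by multiplicities. Homotheties preserve this stratification. Hence, for $U$ open and convex and $z \in U$, the inclusions $Q_d(\{z\}) \subset Q_d(U) \subset Q_d$ induce isomorphisms in homology.

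\begin{definition}
Let $\Rr = \bigoplus_d H_*(Q_d) = \bigoplus_d H_*(X^d)$, with the product induced by (\ref{glue}) for a left and a right half-plane.
\end{definition}

Gluing along two lines shows that the product is associative. The monodromy at infinity gives $\Rr$ a further grading by $\Gamma$.

\section{The central fibre}\label{central}

\subsection{A decomposition into Hessenberg varieties}

Put $s^m = t$ and let $\Gr = L((s))/L[[s]]$. A point of $\Gr$ is an $L$-torsor on the $s$-line with a trivialisation outside $0$. The constant section $v$ extends across $0$ on the closed subset
$$ X = \{ h \in \Gr \mid h^{-1} v \in V[[s]] \}. $$
For $g \in \Gamma$, the automorphism $\theta_g(h)(s) = g\, h(\zeta s)$ preserves $X$. A fixed point is a $\mu_m$-equivariant pair. It descends to the $t$-line if and only if $\mu_m$ acts trivially on the fibre of the torsor at $s=0$. This condition is open and closed on the fixed locus, and we denote by $X_g$ the subset that it defines.

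A framed $\Gamma$-torsor on $\CC^*$ is determined by its monodromy, and it becomes trivial on the punctured $s$-line. Therefore
$$ \coprod_d X^d = \coprod_{g \in \Gamma} X_g.$$

For a dominant cocharacter $\lambda$, let $\Gr^\lambda = L[[s]] s^\lambda$ and let $\Gr^{\leq \lambda}$ be its closure. We put
$$Z_\lambda = X \cap \Gr^\lambda, \qquad Z^g_\lambda = X_g \cap \Gr^\lambda, \qquad X_g^{\leq \lambda} = X_g \cap \Gr^{\leq \lambda}.$$
On $Z_\lambda$ the function $f(h^{-1}v)$ vanishes to order $d(\lambda)$ in $s$. So $X^d$ is the union of the $Z_\lambda^g$ with $d(\lambda) = md$.

Let $H_\lambda^g$ be the set of $kP_\lambda \in H_\lambda$ such that $k^{-1}gk$ lies in $P_\lambda$ and has Levi component $\lambda(\zeta)^{-1}$. It is a union of components of the fixed locus of $g$, hence smooth and projective. Finally let
\begin{equation}\label{delta}
\delta(\lambda) = \sum_{\langle \alpha, \lambda \rangle > 0} \Big\lfloor \frac{\langle \alpha, \lambda \rangle}{m} \Big\rfloor - \sum_{\langle w, \lambda \rangle > 0} \Big\lfloor \frac{\langle w, \lambda \rangle}{m} \Big\rfloor .
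\end{equation}

\begin{proposition}\label{paving}
The variety $Z_\lambda^g$ is empty or smooth of pure dimension $\delta(\lambda)$, and the map $\rho(ks^\lambda) = k(0)P_\lambda$ makes it an affine bundle over $H_\lambda^g$. The restriction $H_*(X_g^{\leq \lambda}) \to H^{\mathrm{BM}}_*(Z^g_\lambda)$ is surjective, and
$$ H_i(Q_d) \simeq \bigoplus_{g \in \Gamma} \ \bigoplus_{\substack{\lambda \text{ dominant} \\ d(\lambda) = md}} H^{2\delta(\lambda) - i}(H_\lambda^g).$$
\end{proposition}

\begin{proof}
The preimage of $Z_\lambda$ in $L[[s]]$ is defined by $k^{-1}v \in V[[s]] \cap s^\lambda V[[s]]$. Modulo a high power of $s$, this is the preimage of a linear subspace under an \'etale map. So $Z_\lambda$ is smooth.

Loop rotation preserves $Z_\lambda$, commutes with $\theta_g$, and contracts $Z_\lambda$ through $\rho$ onto its fixed locus $H_\lambda$. A point $ks^\lambda$ with $k \in L$ is fixed by $\theta_g$ if and only if $p = k^{-1}gk$ lies in $P_\lambda$. In this case
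$$\theta_g(ks^\lambda) = ks^\lambda \cdot (s^{-\lambda} p s^\lambda) \lambda(\zeta),$$
and the value of $s^{-\lambda}ps^\lambda$ at $s=0$ is the Levi component of $p$. Thus the smooth variety $Z_\lambda^g$ is contracted onto $H_\lambda^g$. It is an affine bundle over it by the theorem of Bia\l{}ynicki-Birula.

Since its torsor descends, a point of $Z_\lambda^g$ has a representative $h \in L((s))$ with $\theta_g(h) = h$. The tangent space to $\Gr^\lambda$ and the normal space to $Z_\lambda$ at this point are
$$ (\operatorname{Ad}(h^{-1})\fl[[s]] + \fl[[s]])/\fl[[s]] \quad \text{and} \quad (h^{-1}V[[s]] + V[[s]])/V[[s]],$$
on which $\theta_g$ acts by $s \mapsto \zeta s$. Filter them by the order $j \geq 1$ of the pole. The graded pieces have dimensions $\#\{\alpha : \langle \alpha,\lambda\rangle \geq j\}$ and $\#\{w : \langle w,\lambda\rangle \geq j\}$, and $\theta_g$ acts on them by $\zeta^{-j}$. Taking invariants gives $\delta(\lambda)$.

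By Lemma \ref{positive}, the projective variety $X^d$ has finitely many strata. For each of them $H_i^{\mathrm{BM}}(Z_\lambda^g) \simeq H^{2\delta(\lambda)-i}(H_\lambda^g)$ is pure of weight $-i$. So the connecting maps of the stratification vanish, which gives the last two assertions.
\end{proof}

\subsection{Smallness}

\begin{proposition}\label{small}
Let $V$ be one of the representations (\ref{table}).
\begin{enumerate}
\item Over the reduced divisors, $Q_d$ is the Hurwitz space of simply branched covers of $\CC$ of degree $n$, not necessarily connected, with sheets labelled on $\{\operatorname{Im} t \ll 0\}$.
\item For $d \geq 2$ we have $2 \dim X^d < d-1$. Hence $\pi$ is small.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) At a simple zero $z$ of $f(\phi)$, the map $\xi \mapsto \xi\phi(z)$ has corank one. So $\phi(z)$ lies in the dense orbit of the irreducible hypersurface $f=0$. This orbit is contained in $V'$, since $V'$ is open, $L$-stable and meets the hypersurface. The assertion follows from (E2).

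(2) Let $S \subset X^d$ be irreducible of dimension $r$. After an \'etale base change we trivialise the torsor along the formal disc, and obtain a family of arcs $\phi \in V[[t]]$ on which $f$ has order $d$. Each $L[[t]]$-orbit arises from at most $|\Gamma|$ points of $X^d$, which differ by the framing.

Fix $M > 2d$. The Jacobian of $k \mapsto k\phi$ has order $d$. So the orbit of $\phi$ modulo $t^M$ has codimension $d$, and by Hensel's lemma any arc congruent to $\phi$ modulo $t^M$ is conjugate to $\phi$. The orbits of the family therefore sweep out a set of jets of codimension $d-r$. The jets on which $f$ has order at least $d$ have codimension at least $d \cdot \lct(f)$ \cite{Mus}. By (E3) we get $r \leq 3d/10$. This gives $r=0$ for $d \leq 3$, and $2r < d-1$ for all $d \geq 2$.

The stratum of divisors $\sum d_j z_j$ has codimension $\sum (d_j-1)$, and the fibre over it is $\prod X^{d_j}$. So $\pi$ is small.
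\end{proof}

\section{Finite generation}\label{sectionfg}

In this section $V$ is any \'etale representation as in Section \ref{prelim}. For an effective dominant cocharacter $\mu$, let $z_\mu \in \Rr$ be the fundamental class of the closure of $Z^1_{m\mu}$. Note that $Z^1_{m\mu}$ is the variety $Z_\mu$ formed with the variable $t$ in place of $s$. The class $z_\mu$ has even homological degree and trivial monodromy. It is $\Gamma$-invariant, because $\Gamma \subset L$ preserves $Z^1_{m\mu}$.

\begin{lemma}\label{centre}
The classes $z_\mu$ are central in $\Rr$.
\end{lemma}

\begin{proof}
Place a cycle $y$ at $0$ and the closure of $Z^1_{m\mu}$ at $u$, and move $u$ along a half-circle from $-1$ to $1$. The monodromy around $u$ is trivial, so $y$ is unchanged. The identification of the first factor changes at most by an element of $\Gamma$, which fixes $z_\mu$. Thus $z_\mu y = y z_\mu$.
\end{proof}

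\subsection{The leading term of a product}

Let $\lambda$ be a dominant cocharacter in an effective face $F$, and let $\mu \in \overline F$ be a cocharacter. Then $\nu = \lambda + m\mu$ lies in $F$ and $\nu(\zeta) = \lambda(\zeta)$. Hence $H_\nu^g = H_\lambda^g$ for all $g \in \Gamma$.

\begin{lemma}\label{leading}
Let $a \in H^*(H^g_\lambda)$, and let $y \in H_*(X_g^{\leq \lambda})$ restrict to $\rho^*a \cap [Z^g_\lambda]$. Then $z_\mu y$ comes from a class in $H_*(X_g^{\leq \nu})$ which restricts to $\rho^*a \cap [Z^g_{\nu}]$.
\end{lemma}

\begin{proof}
\textit{Step 1. The product as a specialisation.} Let $\Gg \to \CC$ be the Beilinson--Drinfeld Grassmannian whose fibre at $u$ parametrises $L$-torsors on the $s$-line with a trivialisation outside $s(s^m-u)=0$. Let $\Oo_u$ be the completion of $\CC[s]$ along this divisor. Let $\Gg^\circ$ be the orbit, under the group scheme with fibres $L(\Oo_u)$, of the section
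$$\sigma(u) = (s^m-u)^\mu s^\lambda.$$
It is smooth over $\CC$ and open in its closure $\overline{\Gg^\circ}$, which is projective over $\CC$. The fibres of $\Gg^\circ$ are $(\Gr^\mu)^m \times \Gr^\lambda$ for $u \neq 0$ and $\Gr^{\nu}$ for $u=0$, and the fibres of $\overline{\Gg^\circ}$ are their closures. See \cite[\S 3.1]{Zhu}.

The automorphism $\theta_g$ acts on $\Gg$ over $\CC$. Let $\Yy \subset \overline{\Gg^\circ}$ be the closed set of fixed points for which $v$ extends to a regular section and the action on the fibre at $s=0$ is trivial. Put $\Zz = \Yy \cap \Gg^\circ$. For $u \neq 0$ the roots of $s^m-u$ are permuted freely and transitively. Therefore
$$ \Yy_u = X_1^{\leq m\mu} \times X_g^{\leq \lambda}, \qquad \Zz_u = Z^1_{m\mu} \times Z^g_\lambda, \qquad \Yy_0 = X_g^{\leq \nu}, \qquad \Zz_0 = Z^g_\nu.$$
Over $-1 \leq u < 0$ we trivialise these families, using the coordinate $t-u$ on the first factor.

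By descent, $\Yy$ maps to $Q_d$ with $d = d(\nu)/m$. On $\Yy_{-1}$ this map is the gluing map, up to the action of $\Gamma$ on the first factor. So $z_\mu y$ is the image of $z_\mu \times y \in H_*(\Yy_{-1})$. As $\Yy$ is proper over $\CC$, it is also the image of the specialisation of this class under
$$ H_i(\Yy_{-1}) \simeq H^{\mathrm{BM}}_{i+1}(\Yy_{(-1,0)}) \longrightarrow H_i(\Yy_0).$$
Specialisation commutes with restriction to open subsets. It therefore suffices to compute it in the family $\Zz$.

\textit{Step 2. The family $\Zz$ is smooth.} Since $\mu \in \overline F$, the integers $\langle w,\mu\rangle$ and $\langle w,\lambda\rangle$ never have opposite signs. Hence, for every $u$ including $u=0$, the section $v$ extends at the point $k\sigma(u)$ if and only if each $w$-component of $k^{-1}v$ is divisible by the monic polynomial
$$ p_w = (s^m-u)^{\max(\langle w,\mu\rangle,0)} s^{\max(\langle w,\lambda\rangle,0)}.$$
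The degree of $p_w$ does not depend on $u$. So, modulo a high power of $s(s^m-u)$, this condition says that $k^{-1}v$ lies in a subbundle of a vector bundle over the $u$-line. The map $k \mapsto k^{-1}v$ is \'etale on these truncations. The locus in $\Gg^\circ$ where $v$ extends is therefore smooth over $\CC$. So is the fixed locus of $\theta_g$ in it, and so is $\Zz$, which is open and closed in this fixed locus.

\textit{Step 3. Conclusion.} As $P_\nu = P_\lambda$, the formula $k\sigma(u) \mapsto k|_{s=0}P_\lambda$ defines a morphism $\Gg^\circ \to L/P_\lambda$. On $\Zz_u$ with $u \neq 0$ it is $\rho$ applied to the second factor, and on $\Zz_0$ it is $\rho$. It thus restricts to a morphism $\tilde\rho \colon \Zz \to H^g_\lambda$. The class $z_\mu \times y$ restricts to $\tilde\rho^*a \cap [\Zz_u]$. In a smooth family this specialises to $\tilde\rho^* a \cap [\Zz_0]$, as claimed.
\end{proof}

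\subsection{The finiteness theorem}

\begin{theorem}\label{fg}
The ring $\Rr$ is a finite module over the central subalgebra generated by finitely many of the $z_\mu$. This subalgebra has Krull dimension $\operatorname{rank} L$.
\end{theorem}

\begin{proof}
Let $F$ be an effective face in the dominant cone. By Gordan's lemma the monoid $\overline F \cap X_*(T)$ has a finite set $S_F$ of non-zero generators. The set $F \cap X_*(T)$ is an ideal in this monoid, hence finitely generated. It is then also finitely generated under translation by $mS_F$. So all but finitely many $\nu \in F \cap X_*(T)$ can be written
$$\nu = \lambda + m\mu, \qquad \lambda \in F \cap X_*(T), \quad \mu \in S_F.$$
Let $\Rr_0$ be the subalgebra generated by the $z_\mu$ with $\mu \in \bigcup_F S_F$. It is central by Lemma \ref{centre}. Let $M \subset \Rr$ be the $\Rr_0$-submodule generated by the finite-dimensional spaces $H_*(X_g^{\leq \nu})$, where $g \in \Gamma$ and $\nu$ is one of the finitely many exceptions.

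We show that $M$ contains the image of $H_*(X_g^{\leq \nu})$ for every effective dominant $\nu$. We use induction on $d(\nu)$ and, for fixed $d(\nu)$, on the dominance order. We may assume that $\nu = \lambda + m\mu$ as above. A class $x \in H_*(X_g^{\leq \nu})$ restricts to $\rho^*a \cap [Z_\nu^g]$ for some $a$. By Proposition \ref{paving} there is a class $y$ as in Lemma \ref{leading} for this $a$. We have $y \in M$, because $d(\lambda) < d(\nu)$ by Lemma \ref{positive}. By Lemma \ref{leading}, the class $x - z_\mu y$ comes from the union of the strata $Z_{\nu'}^g$ with $\nu' < \nu$. By Proposition \ref{paving}, the homology of this union is spanned by the images of the $H_*(X_g^{\leq \nu'})$ with $\nu'<\nu$ effective. Hence $x \in M$, and $M = \Rr$.

The Krull dimension of $\Rr_0$ is now the order of growth in $D$ of $\sum_{d \leq D} \dim H_*(Q_d)$. There are only finitely many varieties $H_\lambda^g$, so Proposition \ref{paving} and Lemma \ref{positive} bound this order by $\operatorname{rank} L$. Conversely, all weights of $V$ are negative on some central cocharacter. The dominant $\mu$ with $V_\mu = V$ therefore fill a cone of full dimension, and $H^1_{m\mu} = L/P_\mu$ is non-empty for each of them.
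\end{proof}

Together with Proposition \ref{paving}, this proves Theorem \ref{thm2}.

\section{Interpretation of the homology}\label{interpretation}

\subsection{Vanishing cycles}

Let $\Sigma = \Sym^d(i\RR) \subset \Sym^d \CC$, and let $p_2 = \sum z_j^2$ be the second power sum. Constructibility refers to the stratification by multiplicities. For the next lemma compare \cite{KaS}.

\begin{lemma}\label{exact}
For a constructible complex $K$, the complex $R\Gamma_\Sigma(\Sym^d \CC, K)$ is the stalk at $d \cdot 0$ of the vanishing cycles of $K$ along $p_2$. The functor $K \mapsto R\Gamma_c(\Sigma, K)$ sends perverse sheaves to vector spaces in degree $0$, and it is exact on them.
\end{lemma}

\begin{proof}
Write $z_j = x_j + iy_j$. Scaling the $x_j$ identifies the complement of $\Sigma$ with $\{\sum x_j^2 = 1\} \times \RR_{>0}$, and $K$ is pulled back from the first factor. The open subset $\{\re p_2 > 0\}$ meets each ray in a non-empty interval. So we may replace supports in $\Sigma$ by supports in $\{\re p_2 \leq 0\}$. By homogeneity, the result is the stalk at the origin of $R\Gamma_{\{\re p_2 \leq 0\}}K$.

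The restriction of this complex to $p_2=0$ is the complex of vanishing cycles, and it is perverse if $K$ is \cite[\S 8.6, \S 10.3]{KS}. On a stratum we have $p_2 = \sum d_j z_j^2$, which is critical only at the origin. The vanishing cycles are thus supported at a point, hence concentrated in degree $0$. The second assertion follows by Verdier duality.
\end{proof}

\subsection{Link to Nichols algebras}

Until Section \ref{linkhiggs}, $V$ is one of the representations (\ref{table}).

\begin{proposition}\label{bar}
The degree $d$ part of $\BB_n$ is dual to $H^d_c(Q_d(i\RR))$. There are isomorphisms
$$ \Ext^{k,d}_{\BB_n}(\CC,\CC) \simeq H_{d-k}(Q_d),$$
under which the part of trivial $S_n$-degree corresponds to trivial monodromy. They identify the Yoneda product with the product of $\Rr$, up to a sign which is a bicharacter of the bidegrees.
\end{proposition}

\begin{proof}
By Proposition \ref{small}, $K_d$ is the intermediate extension of its restriction to the reduced divisors. By Lemma \ref{exact}, $H_c^*(Q_d(i\RR))$ is concentrated in degree $d$. We call this space $B_d$.

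\textit{Step 1. A cobar complex.} Filter $\Sym^d \CC$ by the closed sets of divisors supported on at most $k$ vertical lines. Consider the divisors with $d_1, \dots, d_k > 0$ points on $k$ lines, read from left to right. By (\ref{glue}), their preimage in $Q_d$ is
$$\{x_1 < \dots < x_k\} \times Q_{d_1}(i\RR) \times \dots \times Q_{d_k}(i\RR).$$
Its compactly supported cohomology is $B_{d_1} \otimes \dots \otimes B_{d_k}$, in degree $d+k$. The spectral sequence of the filtration therefore reduces to a single complex.

For $k=1$ the differential consists of maps $\Delta \colon B_{a+b} \to B_a \otimes B_b$. For any $k$ it comes from the merging of two adjacent lines, and by (\ref{glue}) the other lines split off as a product. So it is a signed sum of the maps $1 \otimes \Delta \otimes 1$. Thus $B = \bigoplus B_d$ is a graded coalgebra, and our complex is its cobar complex.

The same complex computes $H_c^*(Q_d(U))$ for a left or right half-plane $U$. Extension by zero along (\ref{glue}) induces concatenation of tensors, which is the Yoneda product up to Koszul signs. Under Poincar\'e duality on the manifolds $Q_d$, extension by zero becomes pushforward in homology. We obtain
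\begin{equation}\label{ext}
\Ext^{k,d}_{B^*}(\CC,\CC) \simeq H_c^{d+k}(Q_d) \simeq H_{d-k}(Q_d),
\end{equation}
compatibly with products as stated, where $B^*$ is the graded dual algebra.

\textit{Step 2. The algebra $B^*$.} Apply Step 1 to the part of $Q_d$ over the reduced divisors. By Proposition \ref{small} this is the Hurwitz space. We obtain the Fox--Neuwirth complex with coefficients in the permutation representation on $d$-tuples of transpositions. By \cite[\S\S 3--4]{ETW}, this complex is dual to the bar complex of the quantum shuffle algebra of $U_n$. Indeed, two lines merge by shuffling their points, and the sign in the braiding accounts for the orientations of the cells.

Let $j$ be the inclusion of the reduced divisors. It is affine, so $j_! j^* K_d \to K_d$ is a surjection of perverse sheaves. By Lemma \ref{exact}, extension by zero is then a surjective map of coalgebras onto $B$. Dually, $B^*$ is a subalgebra of the quantum shuffle algebra, and it contains $U_n$. The $S_n$-degree of a tuple is the total monodromy.

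The indecomposable elements of $B^*$ in degree $d$ are dual to $\Ext^{1,d}_{B^*}(\CC,\CC)$. By (\ref{ext}) this space is $H_{d-1}(X^d)$, which vanishes for $d \geq 2$ by Proposition \ref{small}. So $B^*$ is generated by $U_n$, that is $B^* = \BB_n$.
\end{proof}

\begin{proposition}\label{top}
The algebra $\BB_n$ vanishes in degrees $d > N$, and it does not vanish in degree $N$.
\end{proposition}

\begin{proof}
Put $W = p_2 \circ \pi \colon Q_d \to \CC$. By Proposition \ref{bar}, Lemma \ref{exact} and proper base change, the degree $d$ part of $\BB_n$ is the cohomology on $X^d$ of the vanishing cycles of $W$. Translating a non-zero point of the divisor changes $W$ to first order. So all critical points of $W$ lie in $X^d$.

Represent a point of $X^d$ by $\phi \in V[[t]]$. The tangent space is $V[[t]]/\fl[[t]]\phi$. Near this point $W$ is the contour integral $\frac{1}{2\pi i}\oint t^2 \, \partial_t \log f(\phi)\, dt$. Integrating by parts gives
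\begin{equation}\label{dW}
dW(\dot\phi) = -2 \Res_{t=0} \ \langle t \cdot \dlog f(\phi), \dot\phi \rangle \, dt, \qquad \dot\phi \in V[[t]],
\end{equation}
where $\dlog f(\phi) \in V^*((t))$ is the gradient of $\log f$ evaluated at $\phi$. So the point is critical if and only if $\psi = t \cdot \dlog f(\phi)$ lies in $V^*[[t]]$. By Lemma \ref{sato}, $f^*(\psi)$ is a non-zero multiple of $t^N/f(\phi)$, which has order $N-d$. Hence there is no critical point for $d>N$.

Let $d = N$. At a critical point $f^*(\psi)$ is a unit and $\psi = \dlog f(\phi/t)$. Since $\dlog f$ is finite, $\phi/t$ is an arc in $V^\circ$, so $\phi$ is conjugate to $tv$. Conversely $\phi = tv$ is critical. The critical locus is thus finite and non-empty, and an isolated critical point has non-zero Milnor number.
\end{proof}

\begin{theorem}[Finite generation]\label{mainthm}
Let $n \in \{3,4,5\}$ and let $A$ be $\BB_n$ or $\Ee_n$.
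\begin{enumerate}
\item The ring $\Ext^*_A(\CC,\CC)$ is a finite module over a finitely generated central subalgebra, of Krull dimension $2$, $4$ and $8$ respectively.
\item For every finite-dimensional $A$-module $M$, the module $\Ext^*_A(\CC,M)$ is finitely generated over this ring.
\item Let $H = A \# \CC S_n$. The ring $H^*(H,\CC)$ is finitely generated, and $H^*(H,M)$ is a finitely generated module over it for every finite-dimensional $H$-module $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Theorem \ref{fg}, $\Rr$ is finite over the central subalgebra generated by finitely many squares $z_\mu^2$, whose dimension is $\operatorname{rank} L$. These elements have even bidegree, so the signs in Proposition \ref{bar} do not affect multiplication by them. This proves the assertion for $\BB_n$.

Twisting an $S_n$-graded algebra by a normalised $2$-cocycle rescales its cobar complex, and twists its Ext algebra by a $2$-cocycle. The $z_\mu^2$ have trivial $S_n$-degree, so multiplication by them is again unchanged. This proves the assertion for $\Ee_n$.

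(2) The algebra $A$ is finite-dimensional and connected graded, so $M$ is an iterated extension of copies of $\CC$. The ring in (1) is Noetherian, and we conclude with the long exact sequences.

(3) We have $H^*(H,M) = \Ext^*_A(\CC,M)^{S_n}$. The centre of $\Ext^*_A(\CC,\CC)$ is finitely generated by (1). By Noether's theorem it is finite over its ring of $S_n$-invariants, which is finitely generated. Both $H^*(H,\CC)$ and $H^*(H,M)$ are submodules of finite modules over this ring.
\end{proof}

\begin{remark}
Propositions \ref{paving} and \ref{bar} express each space $\Ext_{\BB_n}^{k,d}(\CC,\CC)$, and not only its invariant part, through a finite list of Hessenberg varieties. As a check, take $n=3$ and let $\mu$ act on binary cubics with weights $0,-1,-2,-3$. Then $d(\mu) = 6$ and $H^1_{m\mu} = \PP^1$, so $z_\mu$ lies in $\Ext^{4,6}$. This is the bidegree of the polynomial generator found in \cite{SV}.
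\end{remark}

\subsection{Link to Higgs bundles}\label{linkhiggs}

Let $(L,V)$ come from a distinguished nilpotent element $e$ of a simple adjoint group $G$, and let $C$ be a smooth projective curve of genus $g_C$ with a divisor $D$. Stable Higgs bundles fixed by scaling the Higgs field are Hodge bundles, see \cite{BCGT}. For the grading attached to $e$, these are the pairs $(E',\phi)$ where $E'$ is an $L$-torsor and $\phi \in H^0(C, V_{E'}(D))$. Given $(E,\phi) \in \Qq_d(C)$, we obtain such a pair by twisting $E$ by $\Oo_C(-D)$ through the grading cocharacter.

\begin{proposition}\label{higgs}
\leavevmode
\begin{enumerate}
\item If $\deg D$ is large in terms of $d$ and $C$, these Higgs bundles are stable, and $\Qq_d(C)$ is a union of connected components of the stack of stable Hodge bundles.
\item If $d > N(2g_C-2)$, the map $\Qq_d(C) \to \Pic^d(C)$ is smooth.
\end{enumerate}
\end{proposition}

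\begin{proof}
(1) Let $\fp \subset \fg_{E'}$ be a subbundle of proper parabolic subalgebras containing $\phi$. We must show that $\deg \fp < 0$. Passing to the associated graded and saturating does not decrease the degree, so we may assume that $\fp = \bigoplus \fp_i$ is graded. Then
$$\deg \fp = \sum_i \deg \fp_i(iD) - \deg D \cdot \sum_i i \operatorname{rk} \fp_i.$$
The first sum is bounded above independently of $D$, because $\fp_i(iD) \subset (\fg_i)_E$ and $\Qq_d(C)$ is of finite type.

At a general point of $C$ we identify $\phi$ with $e$. For $i>0$ the map $(\ad e)^{2i}$ embeds $\fp_{-i}$ in $\fp_i$, so the second sum is non-negative. If it vanished, these maps would be bijective, and $\fp$ would be stable under the $\mathfrak{sl}_2$-triple of $e$. The triple would then lie in $\fp$, hence in a proper Levi subalgebra. This is impossible since $e$ is distinguished. So $\deg \fp < 0$ for $\deg D$ large.

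The stack $\Qq_d(C)$ is open among Hodge bundles by definition. It is closed in the stable locus because it is proper and the stable locus is separated.

(2) A cotangent vector to $\Pic^d(C)$ is a holomorphic form $\eta$. Its pullback sends a tangent vector $\dot\phi$ to $\pm\sum \Res \, \langle \eta \cdot \dlog f(\phi), \dot\phi \rangle$, where the sum runs over the zeros of $f(\phi)$. As in (\ref{dW}), this vanishes if and only if $\eta \cdot \dlog f(\phi)$ is regular. By Lemma \ref{sato}, $\eta^N/f(\phi)$ is then regular. For $\eta \neq 0$ this forces $d \leq N(2g_C-2)$.
\end{proof}

\end{document}
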